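\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rmk}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\del}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\nor}[2]{\|#1\|_{#2}}
\newcommand{\jx}{\langle x\rangle}

\begin{document}

\title{Collapse and nucleation of skyrmions for\\ the Landau--Lifshitz equation with helicity term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth solutions of the undamped Landau--Lifshitz equation with helicity term on $\R^2$ can blow up in finite time. In fact, every sufficiently small equivariant skyrmion with nearly minimal Dirichlet energy collapses after a suitable rotation of its spins. We also construct a solution of energy exactly $4\pi$ which collapses without leaving any radiation. Its radius is asymptotic to $|bt|/|\log|t||$, where $b$ is the helicity constant, and it is unique among equivariant solutions. Its time reversal emerges from a constant map, so finite energy weak solutions are not unique even for constant data. In a strong applied field, $4\pi$ is the sharp energy threshold for global regularity of equivariant skyrmions.
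\end{abstract}

\section{Introduction}

We study the formation of singularities for the equation
\begin{equation}\label{LL}
\rd_tu=u\times\big(-\Delta u+b\,\nabla\times u+W'(u_3)k\big),\qquad u(t):\R^2\to\mathbb S^2 .
\end{equation}
Here $k=(0,0,1)$, $b\ne0$ is a real constant, $W$ is a smooth function with $W(1)=0$, and
\[
\nabla\times u=(\rd_2u_3,\,-\rd_1u_3,\,\rd_1u_2-\rd_2u_1).
\]
The equation describes a thin chiral magnet without damping. The helicity term $b\,\nabla\times u$ comes from the Dzyaloshinskii--Moriya interaction, and $W$ accounts for an applied field and anisotropy. The case $W=0$ is included. With summation over $j=1,2$, an equivalent form is
\begin{equation}\label{div}
\rd_tu=-\rd_j(u\times\rd_ju)-b\,u_j\rd_ju+W'(u_3)\,u\times k .
\end{equation}
A \emph{weak solution} is a distributional solution of \eqref{div} with $u-k\in L^\infty_tH^1\cap C_tL^2$.

Smooth solutions conserve the energy
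\[
\cE(u)=\int_{\R^2}\frac12|\nabla u|^2+\frac b2\,(u-k)\cdot(\nabla\times u)+W(u_3)\,dx .
\]
They do not conserve the mass $M=\int m\,dx=\frac12\nor{u-k}2^2$, where $m=1-u_3$. Instead,
\begin{equation}\label{mass}
\frac{dM}{dt}=b\int_{\R^2}m\,(\rd_1u_1+\rd_2u_2)\,dx .
\end{equation}

\bigskip
The helicity term is known to prevent collapse in the static problem. It lowers the least energy of a skyrmion below $4\pi$, the Dirichlet energy of a harmonic sphere, and this produces minimizers \cite{Mel}; see also \cite{DM,LM,GW}. Much less is known about the undamped evolution. Shimizu \cite{Sh} proved local well-posedness for $W=0$ in $k+H^n$, $n\ge3$ an integer, and in $k+H^s$, $s>2$, for maps homotopic to a constant. Global weak solutions of a boundary value problem are constructed in \cite{CQ}, and the stability of one-dimensional walls is treated in \cite{IMS}. To our knowledge it has been open whether the local solutions of \eqref{LL} can become singular.

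For Schr\"odinger maps ($b=0$, $W=0$), blow-up was established by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{P}. Further rates are obtained in \cite{JXYZ}, and the damped equation is treated in \cite{XZ,WZZ}. These works rely on accurate approximate solutions. When $b=0$ the mass is conserved, so a collapsing solution must leave radiation behind. We show that the helicity term itself drives collapse, and that it can remove a skyrmion without a trace.

\bigskip
Let $R=k\times{}$ be the generator of rotations about $k$. We denote by $\Sigma$ the set of equivariant maps $u=e^{\theta R}v(r)$ into $\mathbb S^2$ such that $v(0)=-k$ and
\[
\nor{u-k}X:=\nor{\nabla u}2+\nor{\jx(u-k)}2<\infty .
\]
Such maps cover the sphere once, and $\frac12\nor{\nabla u}2^2\ge4\pi$. We call $u$ \emph{smooth} if $u-k\in H^\infty$, and we write $T_+$ for the maximal existence time of a smooth solution. Put $z=v_1+iv_2$. The \emph{radius} $\lam$ and the \emph{complex radius} $\zeta$ of $u\in\Sigma$ are
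\[
\lam=\max\{r:v_3(r)=0\},\qquad \zeta=\lam\,z(\lam).
\]
Thus $|\zeta|=\lam$ and $\nor{\nabla u}\infty\ge1/\lam$. We use the stereographic coordinate $f=z/(1+v_3)$. The harmonic map with $f=\zeta/r$, and also its profile, is denoted by $Q_\zeta$.

Our first theorem gives blow-up from smooth data.

\begin{thm}\label{T1}
For every $T>0$ there is $\ep>0$ with the following property. Let $u_0\in\Sigma$ be smooth and satisfy
\[
\tfrac12\nor{\nabla u_0}2^2\le4\pi+\ep,\qquad \nor{\jx(u_0-k)}2\le\ep .
\]
Then, for some $\varphi\in[0,2\pi]$, the solution of \eqref{LL} with data $e^{\varphi R}u_0$ has $T_+\le T$, and $\lam(t)\to0$ as $t\to T_+$. In particular, blow-up occurs for data in $k+C_c^\infty$ with energy arbitrarily close to $4\pi$.
\end{thm}

Next we describe collapse at the energy $4\pi$. We call $u\in C(I;\Sigma)$ a \emph{strong solution} if, on each compact subinterval of $I$, it is a uniform limit in $X$ of smooth solutions in $\Sigma$. Strong solutions solve \eqref{div} and conserve energy. Set
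\[
\zeta_*(t)=\frac{b\,t}{|\log|t||}.
\]

\begin{thm}\label{T2}
There are $T_0>0$ and a strong solution $u_*$ on $0<|t|\le T_0$ such that the following hold.\\
(i) (Asymptotics) $\cE(u_*)=4\pi$, and
\[
\nor{u_*(t)-Q_{\zeta_*(t)}}{\dot H^1\cap L^\infty}\le\frac{C}{|\log|t||^{1/2}},\qquad
\nor{u_*(t)-k}2\le\frac{C|t|}{|\log|t||^{1/2}} .
\]
(ii) (Uniqueness) Let $u$ be a strong solution on $(0,T)$ or $(-T,0)$, where $T\le T_0$. If $\cE(u)\le4\pi$ and $\nor{u(t)-k}2\to0$ as $t\to0$, then $u=u_*$.\\
(iii) (Nucleation) The constant datum $k$ has infinitely many weak solutions on $[0,T_0]$. The datum $u_*(-T_0)$ has infinitely many weak solutions on $[-T_0,T_0]$ whose energy is $4\pi$ at every $t\ne0$.
\end{thm}

In a strong field this gives a threshold theorem.

\begin{thm}\label{T3}
There is an absolute constant $C_*$ such that the following holds whenever $W(\sigma)\ge C_*b^2(1-\sigma)$ on $[-1,1]$. Let $u$ be a maximal smooth solution in $\Sigma$.\\
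(a) If $\cE(u)<4\pi$, then $u$ is global in both time directions.\\
(b) If $\cE(u)=4\pi$ and $T_+<\infty$, then $u(t)=u_*(t-T_+)$ for $t$ close to $T_+$.\\
By Theorem \ref{T1}, the number $4\pi$ in (a) cannot be increased.
\end{thm}

\begin{rmk}
(i) Theorems \ref{T2} and \ref{T3} parallel Merle's theorem \cite{Me} on minimal mass blow-up for NLS. A minimal blow-up solution whose rate is set by a lower order term was found for NLS in \cite{LMR}.\\
(ii) Nonuniqueness by reverse bubbling is known for the harmonic map heat flow \cite{BDH,To}. Here the bubble emerges from a constant map. This is impossible for $b=0$, since weak solutions then conserve $M$.\\
(iii) Uniqueness and global regularity are proved only within $\Sigma$. We do not determine the exact rate of the solutions in Theorem \ref{T1}, nor whether $u_*(t)$ is smooth.
\end{rmk}

We now explain the strategy. All three theorems rest on one estimate, Proposition \ref{law}. It says that, on a short time interval of length $T$, the complex radius of a small skyrmion moves on a straight line:
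\[
\zeta(t)\approx\zeta(t_0)+\frac{b\,(t-t_0)}{|\log T|}.
\]
The error is uniform, however close $\zeta$ comes to $0$. A circle of data surrounding $\zeta=0$ is therefore carried off the origin, and one of the solutions must hit it. Formal equations for the size and angle of a skyrmion appear in the physics literature, see e.g.\ \cite{DCG}. The idea of detecting Landau--Lifshitz blow-up topologically in a one-parameter family appears in \cite{BW}.

To prove the estimate we use the frame method of \cite{CSU}, in the form developed near harmonic maps in \cite{GKT,BT}. As in \cite{Sh}, the first order part of the helicity term is treated as a magnetic potential. We remove it by the choice of frame. The forcing at the core of the skyrmion is removed by a logarithmically truncated version of the helical derivative of \cite{Mel,BRS}.

The main analytic point is a Strichartz and local smoothing estimate for the linearized operator in which the scale $\lam(t)$ is an \emph{arbitrary measurable function}. The estimates in \cite{BT,BPT} use the distorted Fourier transform and require control of the variation of $\lam$. We use instead an explicit multiplier which commutes with dilations. Multipliers of this type were used for local decay by Soffer \cite{So}.

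\bigskip
Section \ref{S2} collects facts on smooth solutions and on maps close to $Q_\zeta$. The linear estimate is proved in Section \ref{S3}, and the frame equation is derived in Section \ref{S4}. Section \ref{S5} contains the law of motion and the proof of Theorem \ref{T1}. Theorems \ref{T2} and \ref{T3} are proved in Section \ref{S6}.

\bigskip
We close with notation. The norm $\nor\cdot p$ is that of $L^p(\R^2)$, also for functions of $r$. From now on $s=\log r$, and norms in this variable are marked by $ds$. Constants may depend on $b$ and $W$ unless they are called absolute. We fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and we put $k_1=(1,0,0)$, $k_2=(0,1,0)$. The transformation
\begin{equation}\label{rev}
v(t,r)\mapsto(-v_1,v_2,v_3)(-t,r)
\end{equation}
preserves \eqref{LL} and the energy, and sends $\zeta(t)$ to $-\overline{\zeta(-t)}$. So it suffices to argue in one direction of time.

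\section{Smooth solutions and maps near harmonic maps}\label{S2}

The first lemma is a standard complement to \cite[Theorem 1.1]{Sh}.

\begin{lem}\label{loc}
Smooth data have a unique maximal smooth solution, which depends continuously on the data on compact time intervals. If $T_+<\infty$ and $\nor{u-k}{H^1}$ stays bounded, then
\[
\int^{T_+}\frac{\nor{\nabla u}\infty^2}{\log(2+\nor{u-k}{H^3})}\,dt=\infty .
\]
\end{lem}

\begin{proof}
We recall the covariant energy method of \cite{DW}. Let $D$ be the covariant derivative. The field $Y=D^{n-1}\nabla u$ satisfies
\[
D_tY=-u\times D_jD_jY-b\,u_jD_jY+F .
\]
Here $F$ is a sum of products of derivatives of $u$, each of order at most $n$, with smooth coefficients depending on $u$. The total order of a product is at most $n+2$. A product of total order $n+l$, $l=1,2$, has at least $l+1$ factors. The Gagliardo--Nirenberg inequality therefore gives
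\begin{equation}\label{en}
\frac d{dt}\Big(\nor{u-k}2^2+\sum_{l<n}\nor{D^l\nabla u}2^2\Big)\le C_n(1+\nor{\nabla u}\infty^2)\nor{u-k}{H^n}^2 .
\end{equation}
By the same inequality for sections \cite{DW}, in two dimensions the quantity differentiated here is comparable to $\nor{u-k}{H^n}^2$, with constants depending only on $n$ and $\nor{u-k}{H^1}$. Estimate \eqref{en} holds uniformly when $\ep D_j\rd_ju$ is added to the equation. Letting $\ep\to0$ gives a smooth solution on an interval whose length depends only on the $H^3$ norm. The criterion follows from \eqref{en} with $n=3$.

For two solutions put $\xi=u-\tilde u$. For a bounded Lipschitz weight $\varpi$, \eqref{div} gives
\begin{equation}\label{L2}
\begin{aligned}
\frac12\frac d{dt}\nor{\varpi\xi}2^2=\int&\varpi^2\xi\cdot(\rd_j\tilde u\times\rd_ju)+2\varpi\,\rd_j\varpi\,(u\times\rd_j\xi)\cdot\xi\\
&-b\varpi^2\xi\cdot(\xi_j\rd_ju+\tilde u_j\rd_j\xi)+O(\varpi^2|\xi|^2)\,dx .
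\end{aligned}
\end{equation}
Since $\xi\cdot\tilde u=-|\xi|^2/2$ and $\rd_ju\cdot\tilde u=-\rd_ju\cdot\xi$, the first triple product is $O(|\xi|^2|\nabla u||\nabla\tilde u|)$. Take $\varpi=1$ and integrate the transport term by parts. We obtain a Lipschitz bound in $L^2$, which gives uniqueness and, with \eqref{en} and interpolation, continuous dependence.
\end{proof}

\begin{lem}\label{wt}
Let $u,\tilde u$ be smooth equivariant solutions with $\nor{\nabla u}2+\nor{\tilde u-k}X\le K$. Let $\xi=u-\tilde u$ and $\varpi=\min(\jx,N)$. Then, uniformly in $N\ge1$,
\begin{equation}\label{wt1}
\Big|\frac d{dt}\nor{\varpi\xi}2^2\Big|\le C_K\big(\nor{\varpi\xi}2^2+\nor{\nabla\xi}2^2+\nor\xi\infty^2\big).
\end{equation}
In particular, taking $\tilde u=k$, for $|t-t_0|\le1$ we have
\begin{equation}\label{wt2}
\nor{\varpi(u(t)-k)}2^2\le C_K\big(\nor{\varpi(u(t_0)-k)}2^2+|t-t_0|\big).
\end{equation}
\end{lem}

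\begin{proof}
The function $|\xi|$ is radial. Integrating $\rd_r|\xi|^2$ from $r\ge1$ to infinity gives
\[
\nor{\varpi\xi}\infty^2\lesssim\nor\xi\infty^2+\nor{\varpi\xi}2\nor{\nabla\xi}2 .
\]
Likewise $\nor{\varpi(\tilde u-k)}\infty\le C_K$. Now apply H\"older's inequality to \eqref{L2}.
\end{proof}

These lemmas show that a smooth solution which starts in $\Sigma$ stays in $\Sigma$.

\bigskip
For $a\in\R^3$ let $a^\top=a-(a\cdot v)v$. For $u\in\Sigma$ we define
\[
\Psi=v_r-k^\top/r .
\]
We have $|\nabla u|^2=|\Psi|^2+2\rd_rv_3/r$. Integrating the helicity by parts, we get
\begin{equation}\label{bog}
\cE(u)=4\pi+\tfrac12\nor\Psi2^2-b\int m\,(\rd_1u_2-\rd_2u_1)\,dx+\int W(u_3)\,dx .
\end{equation}
Note that $\nor m2^2\le2M$. Put
\[
w_\lam=\frac{\lam}{\lam^2+r^2},\qquad m_\lam=\frac{2\lam^2}{\lam^2+r^2},\qquad
\cH g(r)=\begin{cases}r^{-2}\int_\lam^rg\,r'dr'&(r\ge\lam),\\[2pt] \int_r^\lam g\,dr'/r'&(r\le\lam).\end{cases}
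\]
Thus $m_\lam$ is the function $m$ of $Q_\zeta$. By Hardy's inequalities, $\cH$ is bounded on $L^2$, on $L^4$ and on $L^2(w_\lam^2dx)$, uniformly in $\lam$. By Cauchy--Schwarz, $\nor{r\cH g}\infty\lesssim\nor g2$.

\begin{lem}\label{near}
There is an absolute constant $\del_0>0$ such that, if $u\in\Sigma$ and $\nor\Psi2\le\del\le\del_0$, then the following hold with absolute constants:
\begin{gather}
|v-Q_\zeta|\lesssim r\cH|\Psi|\lesssim\del,\qquad |\nabla(u-Q_\zeta)|\lesssim|\Psi|+\cH|\Psi|,\label{n1}\\
\lam^2|\log\del|\lesssim M,\qquad \nor m2\lesssim\lam+\del M^{1/2}.\label{n2}
\end{gather}
\end{lem}

\begin{proof}
Let $g=1/f$. Since $df(k^\top)=-f$, we have
\begin{equation}\label{ode}
(rf)_r=r\,df(\Psi),\qquad (g/r)_r=dg(\Psi)/r .
\end{equation}
Integrate the first equation outwards and the second inwards from $r=\lam$. We get $|f-\zeta/r|\lesssim r\cH|\Psi|$ as long as $|f|\le2$, and $|g-r/\zeta|\lesssim r\cH|\Psi|$ as long as $|g|\le2$. For small $\del_0$ these conditions persist on $r\ge\lam$ and on $r\le\lam$, respectively. This proves the first bound in \eqref{n1}. The second follows from the definition of $\Psi$, which vanishes for $Q_\zeta$.

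For $\lam\le r\le c\lam/\del$ we have $|f|\ge\lam/2r$, so $m\gtrsim\lam^2/r^2$. This gives the first bound in \eqref{n2}. Finally $m=\frac12|v-k|^2\lesssim m_\lam+\del^2$, so $\nor m2^2\lesssim\lam\nor m2+\del^2M$.
\end{proof}

We shall also use that any two points $v,\tilde v\in\mathbb S^2$ satisfy
\begin{equation}\label{v3}
|v_3-\tilde v_3|\le(|z|+|v-\tilde v|)\,|v-\tilde v| .
\end{equation}
Examples of maps in $\Sigma\cap(k+C_c^\infty)$ are given by
\begin{equation}\label{ex}
f=\chi(r/\ell)\,\zeta/r,\qquad 0<2|\zeta|\le\ell\le1 .
\end{equation}
They satisfy $\nor\Psi2\lesssim\lam/\ell$, $\nor m2\lesssim\lam$ and $\nor{\jx(u-k)}2^2\lesssim\lam^2\log(\ell/\lam)$.

\section{Linear estimate}\label{S3}

On radial functions we consider
\[
H_\lam=-\Delta+V_\lam,\qquad V_\lam=\frac{2m_\lam}{r^2}=\frac4{r^2}-\frac4{\lam^2+r^2}.
\]
For an interval $I=[t_0,t_1]$ and a measurable function $\lam:I\to(0,\infty)$, put
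\[
\nor\psi S=\nor\psi{L^\infty_tL^2_x}+\nor\psi{L^4_{t,x}}+\nor{V_\lam^{1/2}\psi}{L^2_{t,x}} .
\]

\begin{prop}\label{lin}
Let $\psi$ be radial, with $\psi,\psi_t,\psi_{rr},\psi_r/r,\psi/r^2\in L^\infty_tL^2_x$. Suppose that
\[
\psi_t=iH_{\lam(t)}\psi+F,\qquad F=F_1+F_2+V_\lam^{1/2}F_3+r^{-2}\rd_sF_4 .
\]
Then $\nor\psi S\le C(\nor{\psi(t_0)}2+\mathcal F)$ with an absolute constant $C$, where
\[
\mathcal F=\nor{F_1}{L^1_tL^2_x}+\nor{F_2}{L^{4/3}_{t,x}}+\nor{F_3}{L^2_{t,x}}+\nor{F_4}{L^2_tH^1(ds)} .
\]
\end{prop}

\begin{proof}
Let $y=r^2/(\lam^2+r^2)$, so that $H_\lam=e^{-2s}(-\rd_s^2+4(1-y))$. We write $\langle\cdot,\cdot\rangle$ for the inner product of $L^2(r\,dr)=L^2(e^{2s}ds)$, and $(\cdot,\cdot)$ for that of $L^2(ds)$. Convolutions are taken in $s$.

\medskip
\textit{Step 1.} Define
\[
B\psi=\mathrm{p.v.}\,K*\psi,\qquad K(\sigma)=\frac{e^{-\sigma-2|\sigma|}}{\sinh\sigma}.
\]
The kernel is a truncated Hilbert kernel plus an integrable function. Hence $B$ is bounded on $L^p(ds)$, $1<p<\infty$, and on $H^{-1}(ds)$. Conjugation by a weight whose logarithm is $1$-Lipschitz changes the kernel by at most $|K(\sigma)|(e^{|\sigma|}-1)$, which is integrable. We take the weights $e^s$, $e^{s/2}$ and $(1-y)^{1/2}$. It follows that $B$ is bounded on $L^2(\R^2)$, on $L^4(\R^2)$ and on $L^2(V_\lam dx)$, uniformly in $\lam$. Since $e^\sigma K(\sigma)$ is real and odd, $iB$ is self-adjoint for $\langle\cdot,\cdot\rangle$.

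\medskip
\textit{Step 2.} Integration by parts gives
\[
\re\langle B\psi,H_\lam\psi\rangle=\re(B\psi_s,\psi_s)+4\re(B\psi,(1-y)\psi).
\]
We symmetrize the two kernels. With $\sigma=s-s'$, we have
\begin{align*}
K(\sigma)+K(-\sigma)&=-2e^{-2|\sigma|},\\
K(\sigma)(1-y(s))+K(-\sigma)(1-y(s'))&=-2e^{-2|\sigma|}\big(1-y(s)y(s')\big).
\end{align*}
To check the second identity, scale to $\lam=1$ and use
\[
\frac{r'}{r(1+r^2)}-\frac r{r'(1+r'^2)}=-\frac{r^2-r'^2}{rr'}\cdot\frac{1+r^2+r'^2}{(1+r^2)(1+r'^2)} .
\]
Convolution with $e^{-2|\sigma|}$ equals $4\cG$, where $\cG=(4-\rd_s^2)^{-1}$. Therefore $\re\langle B\psi,H_\lam\psi\rangle=-4\cQ$, where
\begin{align*}
\cQ&=(\cG\psi_s,\psi_s)+4(\cG\psi,\psi)-4(\cG(y\psi),y\psi)\\
&=\int(1-y^2)|\psi|^2ds+\big(\cG(y\psi)_s,(y\psi)_s\big).
\end{align*}
Here we used $(\cG h_s,h_s)+4(\cG h,h)=(h,h)$ for $h=\psi$ and for $h=y\psi$. Writing $\psi=y\psi+(1-y)\psi$, we conclude that
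\begin{equation}\label{coer}
\cQ\gtrsim\nor{V_\lam^{1/2}\psi}2^2+\nor{\psi_s}{H^{-1}(ds)}^2 .
\end{equation}

The operator $B$ does not depend on $\lam$. Hence
\[
\frac d{dt}\langle iB\psi,\psi\rangle=-8\cQ+2\re\langle iB\psi,F\rangle,\qquad
\frac d{dt}\langle\psi,\psi\rangle=2\re\langle\psi,F\rangle .
\]
The contribution of $F_4$ to either pairing is at most $C\nor{\psi_s}{H^{-1}(ds)}\nor{F_4}{H^1(ds)}$. Let $\mathcal X=\nor\psi{L^\infty_tL^2_x}+(\int_I\cQ\,dt)^{1/2}$. Step 1 and \eqref{coer} give
\begin{equation}\label{l1}
\mathcal X^2\lesssim\nor{\psi(t_0)}2^2+\mathcal F\,(\mathcal X+\nor\psi{L^4_{t,x}}).
\end{equation}

\textit{Step 3.} By \eqref{coer} and \eqref{l1}, it remains to show that $\nor\psi{L^4_{t,x}}\lesssim\mathcal X+\mathcal F$. Fix $\phi\in C_c^\infty(\R)$ with integral one. Put $\psi^\flat=\phi*\psi$ and $\psi^\sharp=\psi-\psi^\flat$. These operations are bounded on every $L^p(\R^2)$, and
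\[
\nor{\psi^\sharp}{L^2(ds)}+\nor{\psi^\flat_s}{H^1(ds)}\lesssim\nor{\psi_s}{H^{-1}(ds)} .
\]
Since $\nor{\nabla\psi^\flat}2^2=2\pi\nor{\psi_s^\flat}{L^2(ds)}^2$, the inequality $\nor h4^4\lesssim\nor h2^2\nor{\nabla h}2^2$ gives $\nor{\psi^\flat}{L^4_{t,x}}\lesssim\mathcal X$.

For the other part, write the equation as
\[
\psi_t=r^{-2}(h-i\psi_{ss})+F_1+F_2,\qquad h=4i(1-y)\psi+2(1-y)^{1/2}rF_3+\rd_sF_4 .
\]
With $\phi_1(\sigma)=e^{2\sigma}\phi(\sigma)$, we obtain
\[
\psi^\sharp_t+i\Big(\Delta-\frac4{r^2}\Big)\psi^\sharp
=r^{-2}\big\{h-i\psi^\flat_{ss}-4i\psi^\sharp-\phi_1*(h-i\psi_{ss})\big\}+(F_1+F_2)^\sharp .
\]
The expression in braces has norm $O(\mathcal X+\mathcal F)$ in $L^2(dt\,ds)$. So $e^{2i\theta}\psi^\sharp$ solves the free Schr\"odinger equation with a source of size $O(\mathcal X+\mathcal F)$ in $|x|^{-1}L^2_{t,x}+L^1_tL^2_x+L^{4/3}_{t,x}$. Functions of the form $g=e^{2i\theta}g(r)$ obey the smoothing estimate
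\[
\nor{|x|^{-1}e^{it\Delta}g}{L^2_{t,x}}\lesssim\nor g2 ,
\]
see \cite{BPST}. Its dual, the Strichartz estimates and the Christ--Kiselev lemma \cite{CK} give $\nor{\psi^\sharp}{L^4_{t,x}}\lesssim\mathcal X+\mathcal F$.
\end{proof}

\section{Orthonormal frames and the helical field}\label{S4}

Let $u$ be a smooth solution in $\Sigma$ with $\nor\Psi2\le\del_0$. Complex numbers act on $T_v\mathbb S^2$ through $iY=v\times Y$. We introduce the vector field
\[
P=\tfrac12\big(ik_1^\top+k_2^\top\big).
\]
A direct computation gives $df(P)=i/2$. We also have $\bar zf=m$ and $D_Ya^\top=-(a\cdot v)Y$. Therefore
\begin{equation}\label{id}
D_Yk^\top=-v_3Y,\qquad D_YP=-\tfrac i2\bar z\,Y,\qquad \bar z\,k^\top=2i\,mP .
\end{equation}
The tension field of $u$ has the profile $D_rv_r+v_r/r+v_3k^\top/r^2=(D_r+m/r)\Psi$. Moreover, $u_j\rd_ju$ has the profile $v_1v_r-iv_2k^\top/r$. So \eqref{div} reads
\begin{equation}\label{vt0}
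v_t=-i\Big(D_r+\frac mr\Big)\Psi-bv_1\Psi-b\,\frac{\bar zk^\top}r+iW'k^\top .
\end{equation}

For small $T$ put $L=|\log T|$ and $\eta_T=\eta_0(s/L)$. Here $\eta_0$ is a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,-\frac34]$ and to $0$ on $[-\frac23,\infty)$. We shall use two choices of a cutoff $\eta$ and a set $\Omega$:
\[
\eta=\eta_T,\quad\Omega=\{r\ge T^{3/4}\},\qquad\text{or}\qquad\eta=0,\quad\Omega=\R^2 .
\]
The \emph{helical field} is
\[
\Phi=\Psi+b\eta P .
\]
By \eqref{id}, $(D_r+m/r)P=-\frac i2\bar z\Psi+2mP/r$. Hence \eqref{vt0} becomes
\begin{equation}\label{vt}
v_t=-i\Big(D_r+\frac mr\Big)\Phi+ib\eta_rP+c\Psi-b(1-\eta)\frac{\bar zk^\top}r+iW'k^\top,
\end{equation}
where $c=b(\frac12\eta\bar z-v_1)$. The forcing term $\bar zk^\top/r$, of size $1/\lam$ at the core, has disappeared where $\eta=1$.

We choose the unit tangent field $e$ by
\begin{equation}\label{fr}
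D_re=\tfrac{ib}2v_1e,\qquad e(t,\infty)=k_1,
\end{equation}
and we define $\psi$, $p$ and the real function $A$ by
\[
\Phi=\psi e,\qquad P=pe,\qquad D_te=iAe .
\]
To see that \eqref{fr} makes sense, write $e=\exp(i\beta)e^N$ for $r\ge\lam$, where $e^N$ is the unit vector with $df(e^N)>0$. The connection form $\alpha$ of $e^N$ is smooth and $O(|z|)$ on $\{|f|\le2\}$. It annihilates $k^\top$, because $e^N$ is parallel along meridians. Thus
\begin{equation}\label{beta}
\beta_r=\tfrac b2v_1-\alpha(\Psi),
\end{equation}
and the right side is integrable in $dr$ since $u\in\Sigma$. For $r\le\lam$ the same formula holds in the frame defined by $g=1/f$.

\bigskip
We use brackets to record the structure of error terms. The symbol $[g_1\cdots g_n]$ denotes a finite sum of terms
\[
a(r)\,h(v,e)\,g_1\cdots g_n .
\]
Here $h$ is a fixed smooth function, and $a$ is independent of the solution and bounded uniformly in $T$. Inside a bracket, $\Psi$, $\psi$ and $z$ stand for any of their real components. The symbol $\nabla u$ stands for any component of $v_r$ or $z/r$. For example, $k^\top/r$, $\Psi$, $\eta z$ and $\eta_rz$ are all of the form $[\nabla u]$.

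\begin{prop}\label{eqn}
Let $q=\frac12|\Psi|^2+\Psi_3/r$. Then
\begin{equation}\label{psi}
\psi_t=iH_\lam\psi+i(U-A_1)\psi+ib\,r^{-2}\rd_s(\eta_sp)+\cN,
\end{equation}
where
\begin{align*}
U&=\frac{2(m-m_\lam)}{r^2}+\frac{\Psi_3}r-q+2\int_r^\infty q\,\frac{dr'}{r'},\\
A_1&=[\Psi]+\int_r^\infty\Big(\frac{[\Psi]}{r'}+[\nabla u\,\nabla u]+[z\,\nabla u]+[z]\Big)dr',\\
\cN&=[\nabla u]+[\nabla u\,\Psi]+1_\Omega[\nabla u\,\nabla u].
\end{align*}
Both $\Psi_3/r=\Psi\cdot k^\top/r$ and $q$ are of the form $[\nabla u\,\Psi]$.
\end{prop}

\begin{proof}
Let $\Lambda=D_r+v_3/r$. By \eqref{id}, $D_t\Phi=(\Lambda-\frac i2b\eta\bar z)v_t$. We insert \eqref{vt}, and write $\equiv$ for equality up to terms of the form $\cN$. Since $m_r=-\Psi_3-(1-v_3^2)/r$,
\[
\Lambda\Big(D_r+\frac mr\Big)=D_r^2+\frac1rD_r-\frac{2m}{r^2}-\frac{\Psi_3}r .
\]
The last two terms of \eqref{vt} contribute only to $\cN$. For the others, \eqref{id} gives
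\[
\Lambda(\eta_rP)\equiv r^{-1}D_r(r\eta_rP),\qquad \Lambda(c\Psi)\equiv cD_r\Phi,\qquad
-\tfrac i2b\eta\bar z\,v_t\equiv-\tfrac b2\eta\bar z\,D_r\Phi .
\]
The last two expressions add up to $-bv_1D_r\Phi$. Thus
\[
D_t\Phi\equiv-i\Big(D_r^2+\frac1rD_r-\frac{2m}{r^2}-\frac{\Psi_3}r\Big)\Phi-bv_1D_r\Phi+\frac{ib}rD_r(r\eta_rP).
\]
With $a=bv_1/2$, the choice \eqref{fr} yields
\[
-i\Big(D_r^2+\frac1rD_r\Big)\Phi-2aD_r\Phi=\Big(-i\Delta\psi+\Big(a_r+\frac ar-ia^2\Big)\psi\Big)e\equiv-i(\Delta\psi)e .
\]
It also yields $r^{-1}D_r(r\eta_rP)\equiv r^{-2}\rd_s(\eta_sp)\,e$.

It remains to compute $A$. Commuting $D_r$ and $D_t$ on $e$ gives
\[
A_r=\tfrac b2\rd_tv_1+v_r\cdot iv_t .
\]
Note that $2q=|v_r|^2-|z|^2/r^2$. By \eqref{vt0},
\begin{align*}
v_r\cdot iv_t&=r^{-2}\rd_r(r^2q)-b\,v_2\,\rd_rv_3/r-W'\rd_rv_3,\\
\rd_tv_1&=-\rd_r(k_1\cdot i\Psi)+[\Psi]/r+[\nabla u\,\Psi]+[z\,\nabla u]+[z].
\end{align*}
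Here $\rd_rv_3=k^\top\cdot v_r=[z\,\nabla u]$. These formulas hold for any solution of the differential equation in \eqref{fr} which is Lipschitz in $t$. They show that $A_r\in L^1(dr)$, locally uniformly in $t$. After multiplying such a solution by a time dependent phase, we have $A(t,\infty)=0$. Then $\rd_te\to0$ as $r\to\infty$, so $e(t,\infty)$ is constant, and a constant rotation gives the frame \eqref{fr}. Integrating from infinity, we find $A=q-2\int_r^\infty q\,dr'/r'+A_1$.
\end{proof}

For smooth $u$, both $\Psi$ and $P$ are smooth in $r\ge0$ and are $O(r^2)$ at the origin. Hence $\psi$ has the regularity required in Proposition \ref{lin}. The radius $\lam(t)$ is upper semicontinuous, and so measurable.

\section{A priori estimate and blow-up}\label{S5}

We say that a solution satisfies $(H_T)$ at the time $t_0$ if
\[
\cE(u)\le4\pi+T/L,\qquad M(t_0)\le T^2/L,\qquad \nor{\jx(u(t_0)-k)}2\le1,
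\]
where $L=|\log T|$ as before. The two key statements are the following.

\begin{prop}\label{law}
There is $T_0>0$ such that the following holds for $T\le T_0$. Let $u$ be a smooth solution in $\Sigma$ on $I=[t_0,t_1]$, with $|I|\le T$, which satisfies $(H_T)$ at $t_0$. Then for $t\in I$,
\begin{gather}
\nor\Psi2^2+\lam\lesssim T/L,\qquad M\lesssim T^2/L,\qquad \nor{u-k}X\lesssim1,\label{b1}\\
\Big|\zeta(t)-\zeta(t_0)-\frac{b\,(t-t_0)}L\Big|\lesssim\frac T{L^{3/2}} .\label{b2}
\end{gather}
\end{prop}

\begin{prop}\label{crit}
If the absolute constant $\del_0$ is small enough, the following holds. Let $u$ be a smooth solution in $\Sigma$ with $T_+<\infty$, and suppose that $\nor{\Psi(t)}2\le\del_0$ for $t$ near $T_+$. Then $\lam(t)\to0$ as $t\to T_+$.
\end{prop}

We first deduce the blow-up theorem. Throughout, $T_0$ is decreased whenever necessary.

\begin{proof}[Proof of Theorem \ref{T1}]
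We may assume $T\le T_0$. Let $u^\varphi$ be the solution with data $e^{\varphi R}u_0$. By \eqref{bog} and \eqref{n2}, if $\ep$ is small then every $u^\varphi$ satisfies $(H_T)$ at $t=0$, and $\lam(0)\le|b|T/4L$. Suppose that all these solutions exist on $[0,T]$. Define
\[
\Theta(t,\varphi)=\int_0^\infty\big(\tfrac12-|v^\varphi_3|\big)_+\,z^\varphi\,\frac{dr}r .
\]
By Lemma \ref{loc}, $\Theta$ is continuous on $[0,T]\times\R/2\pi\mathbb Z$. By \eqref{n1} and \eqref{b1}, $z/|z|=\zeta/\lam+O(T^{1/2})$ on the support of the integrand. So $\Theta$ never vanishes, and $\Theta/|\Theta|=\zeta/\lam+O(T^{1/2})$.

The loop $\Theta(0,\varphi)=e^{i\varphi}\Theta(0,0)$ has winding number one. On the other hand, \eqref{b2} gives $|\zeta(T)-bT/L|\le|b|T/2L$ for every $\varphi$. Hence $\re(\Theta(T,\varphi)/b)>0$, and this loop has winding number zero. This is a contradiction. So $T_+\le T$ for some $\varphi$, and $\lam\to0$ by \eqref{b1} and Proposition \ref{crit}. The last assertion follows by taking the data \eqref{ex} with $\ell=1$ and $\zeta$ small.
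\end{proof}

Both propositions are proved by applying Proposition \ref{lin} to \eqref{psi}. Let $\omega$ be any function with $\omega\ge|\psi|+|b|\eta$, so that $|\Psi|\le\omega$. We put
\[
\hat\omega=\omega+\cH\omega,\qquad\Gamma=w_\lam+\hat\omega,\qquad
\mu=\nor\omega{L^\infty_tL^2_x}+\nor\omega{L^4_{t,x}}+\nor{w_\lam\omega}{L^2_{t,x}} .
\]

\begin{lem}\label{apr}
Suppose that $\nor\Psi2\le\del_0$ and $\nor{u-k}X\le K$ on $I=[t_0,t_1]$, and that $\mu\le1$. Then, with an absolute constant $C$,
\begin{align*}
\nor\psi S\le{}&C\big(\nor{\psi(t_0)}2+\mu^2\big)\\
&+C_K\big(|I|^{1/2}\mu+|I|+\nor{1_\Omega w_\lam^2}{L^1_tL^2_x}+\nor{\eta_sp}{L^2_tH^1(ds)}\big).
\end{align*}
\end{lem}

\begin{proof}
By \eqref{n1}, \eqref{v3} and the mapping properties of $\cH$,
\[
|\nabla u|\lesssim\Gamma,\qquad \frac{|m-m_\lam|}{r^2}\lesssim\Gamma\hat\omega,\qquad
\nor\Gamma{L^\infty_tL^2_x}\lesssim1,\qquad \nor{\Gamma\hat\omega}{L^2_{t,x}}\lesssim\mu .
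\]
Minkowski's and Hardy's inequalities give
\[
\Big\|\int_r^\infty h\,dr'\Big\|_2\lesssim\min(\nor h1,\nor{rh}2).
\]
It follows that $\nor U{L^2_{t,x}}\le C\mu$ with $C$ absolute, and that $\nor{A_1}{L^\infty_tL^2_x}\le C_K$. Thus
\[
\nor{(U-A_1)\psi}{L^{4/3}_{t,x}}\le(C\mu+C_K|I|^{1/2})\nor\psi{L^4_{t,x}} .
\]
Next, $|\cN|\lesssim\Gamma+1_\Omega w_\lam^2+\Gamma\hat\omega$. We place the first two terms in $L^1_tL^2_x$. The third has norm $O(|I|^{1/2}\mu)$ in $L^{4/3}_{t,x}$. Proposition \ref{lin} now applies, with $F_3=0$ and $F_4=ib\eta_sp$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
By \eqref{wt2}, $\nor{u-k}X$ is bounded near $T_+$. By \eqref{n2}, so is $\lam$. Suppose first that $\lam\ge\lam_0>0$ near $T_+$. Take $\eta=0$ and $\omega=|\psi|$. Since $w_\lam\le V_\lam^{1/2}$, we have $\mu\le\nor\psi S$. Also $\nor{w_\lam^2}2\lesssim1/\lam_0$. Choose $t_0$ close to $T_+$. Lemma \ref{apr} and a continuity argument give $\nor\psi S\lesssim\del_0$ on $[t_0,T_+)$.

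The function $V_\lam-4/r^2$ is now bounded. So $e^{2i\theta}\psi$ solves the free Schr\"odinger equation on $[t_0,T_+)$ with a source in $L^1_tL^2_x+L^{4/3}_{t,x}$. By Tao's endpoint estimate \cite{Ta}, such a solution with $L^2$ data belongs to $L^2_tL^\infty_rL^2_\theta$. Hence $\psi\in L^2_tL^\infty_x$. By \eqref{n1},
\[
\nor{\nabla u}\infty\lesssim\frac1{\lam_0}+\nor\psi\infty+\int_0^\lam|\psi|\,\frac{dr}r .
\]
Let $N=2+\nor{u-k}{H^3}$. The function $|\psi|=|\rd_1u-u\times\rd_2u|$ vanishes at the origin, so $|\psi|\lesssim N^2r^{1/2}$. We split the last integral at $r=N^{-4}$ and use Cauchy--Schwarz on the outer part. This gives
\[
\nor{\nabla u}\infty^2\le C(u)\big(1+\nor\psi\infty^2+\nor{V_\lam^{1/2}\psi}2^2\big)\log N,
\]
which contradicts Lemma \ref{loc}. Therefore $\liminf_{t\to T_+}\lam(t)=0$.

By \eqref{div}, $u_t$ is bounded in $H^{-1}$, so $\nor{u(t)-u(t')}2^2\le C(u)|t-t'|$. If $\lam(t')\le\lam(t)/100$, then \eqref{n1} gives $\nor{u(t)-u(t')}2\gtrsim\lam(t)$. Hence $\lam(t)^2\le C(u)(T_+-t)$.
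\end{proof}

\begin{proof}[Proof of Proposition \ref{law}]
\textit{Step 1.} We prove \eqref{b1}. By \eqref{bog} and \eqref{mass},
\[
\nor\Psi2^2\lesssim T/L+\nor m2+M,\qquad |dM/dt|\lesssim\nor m2(1+\nor\Psi2).
\]
Since $\nor m2^2\le2M$, a continuity argument gives $M\lesssim T^2$ and $\nor\Psi2^2\lesssim T$. Now \eqref{n2} with $\del=CT^{1/2}$ yields
\[
\lam^2+\nor m2^2\lesssim M/L .
\]
So $|dM/dt|\lesssim(M/L)^{1/2}$, and therefore $M\lesssim T^2/L$. The bounds for $\lam$ and $\Psi$ follow. The bound in $X$ follows from \eqref{wt2}.

\medskip
\textit{Step 2.} Take $\eta=\eta_T$ and $\omega=|\psi|+|b|\eta$. We have $\nor\eta2\lesssim T^{2/3}$, and so
\[
\nor{\psi(t_0)}2\lesssim(T/L)^{1/2},\qquad \mu\lesssim\nor\psi S+T^{1/2}.
\]
Since $\lam\lesssim T$, we have
\begin{equation}\label{tail}
\nor{1_\Omega w_\lam^2}2\lesssim T^{-1/4},\qquad \nor{1_\Omega w_\lam}2+\nor{1_\Omega rw_\lam}\infty\lesssim T^{1/4}.
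\end{equation}
The functions $\eta_s$ and $\eta_{ss}$ are $O(1/L)$ and are supported in an $s$-interval of length at most $L$. Moreover $p_r=[\nabla u]+[z]$, so $\nor{p_s}{L^2(ds)}\lesssim\nor{p_r}2\lesssim1$. Hence
\begin{equation}\label{cut}
\nor{\eta_sp}{H^1(ds)}\lesssim L^{-1/2}.
\end{equation}
Lemma \ref{apr} and a continuity argument now give
\begin{equation}\label{S}
\nor\psi S\lesssim(T/L)^{1/2},\qquad \mu\lesssim T^{1/2}.
\end{equation}

\textit{Step 3.} Let $\chi_T=\chi(r/T^{1/2})$, and define
\[
Z=\int_0^\infty\chi_T\,G(v)\,dr,\qquad G(v)=\frac{z(1+v_3)}2=\frac{2f}{(1+|f|^2)^2}.
\]
We compute $dZ/dt$ from \eqref{vt}. After an integration by parts, the first term of \eqref{vt} contributes
\[
\int_0^\infty\Big(\rd_r\chi_T\,dG(i\Phi)+\chi_T\,(DdG)(v_r,i\Phi)-\chi_T\,\frac mr\,dG(i\Phi)\Big)dr .
\]
The Hessian $DdG$ vanishes at both poles, since $G$ is odd under $z\mapsto-z$. The form $m\,dG$ vanishes to second order at both poles. Also, $\int\eta_r\,dr=-1$, and $\chi_T=1$ on the support of $\eta$. We obtain
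\begin{equation}\label{Zt}
\begin{aligned}
\frac{dZ}{dt}={}&b+\int\rd_r\chi_T\,[\psi]\,dr+\int\chi_T\,[\nabla u\,\nabla u\,\psi]\,r\,dr+b\int\eta_r\big(dG(iP)+1\big)dr\\
&+\int\chi_T\big([\nabla u\,\Psi]+1_\Omega[\nabla u\,\nabla u]\big)r\,dr+\int\chi_T\,[1]\,dr .
\end{aligned}
\end{equation}
The first two integrals are $O(T^{-1/2}\nor\psi2+\nor{\Gamma\psi}2)$. Since $\nor{\Gamma\psi}{L^2_{t,x}}\lesssim\nor\psi S$, their time integrals are $O(T^{1/2}\nor\psi S)$. At $v=k$ we have $iP=-k_1$ and $dG(iP)=-1$. On $\Omega$ we have $|v-k|\lesssim T^{1/4}$, so the third integral is $O(T^{1/4})$. The last two are $O(T^{1/2})$, by \eqref{b1} and \eqref{tail}. Thus \eqref{S} yields
\begin{equation}\label{Z}
|Z(t)-Z(t_0)-b(t-t_0)|\lesssim TL^{-1/2}.
\end{equation}

Finally, $G(Q_\zeta)=2\zeta r^3/(\lam^2+r^2)^2$. By \eqref{n1} and \eqref{b1},
\begin{align*}
Z&=2\zeta\log(T^{1/2}/\lam)+O(\lam+T^{1/2}\nor\Psi2)\\
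&=L\zeta+2\zeta\log(T/\lam)+O(TL^{-1/2}).
\end{align*}
For all $0<\lam\lesssim T/L$ we have $\lam\log(T/\lam)\lesssim TL^{-1}\log L$. So $Z=L\zeta+O(TL^{-1/2})$, and \eqref{Z} gives \eqref{b2}.
\end{proof}

\section{The minimal solution and the threshold}\label{S6}

Let $0<\tau\le T/2$ and $T\le T_0$. Let $u,\tilde u$ be smooth solutions in $\Sigma$, each of which satisfies $(H_T)$ at some time in $[0,\tau]$ and exists up to the time $T$. Objects attached to $\tilde u$ carry a tilde. The fields $\psi,\tilde\psi$ and the integrals $Z,\tilde Z$ are formed with $\eta_T$ and $\chi_T$. We set
\begin{gather*}
\rho(t)=|v-\tilde v|(t,\lam(t)),\qquad \bar\rho=\sup_{[\tau,T]}\rho,\\
\iota=\Big(T^{-1/2}\nor{\psi-\tilde\psi}2+\nor{\jx(u-\tilde u)}2+T^{-1}|Z-\tilde Z|\Big)\Big|_{t=\tau}.
\end{gather*}

\begin{prop}\label{dif}
Assume that $|\zeta-\tilde\zeta|\le\lam/10$ on $[\tau,T]$, and that $\lam\ge|b|T/4L$ on $[T/2,T]$. Then, with constants independent of $\tau$ and $T$,
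\begin{align}
\sup_{[\tau,T]}\nor{u-\tilde u}{X\cap L^\infty}&\lesssim\bar\rho+\iota,\label{d1}\\
\sup_{[T/2,T]}\rho&\lesssim L^{-1/2}\bar\rho+\iota .\label{d2}
\end{align}
\end{prop}

We first show how the two remaining theorems follow.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u_n$ be smooth solutions in $\Sigma$, starting at times $t_n\ge0$. We call the sequence \emph{admissible} if
\begin{gather*}
t_n\to0,\qquad \nor{\jx(u_n(t_n)-k)}2\to0,\\
\limsup_n\cE(u_n)\le4\pi,\qquad \liminf_nT_+(u_n)>0 .
\end{gather*}

\textit{Step 1.} We construct an admissible sequence. Take $t_n\downarrow0$. Let $u_n(t_n)$ be the map \eqref{ex} with $\zeta=\zeta_*(t_n)$ and $\ell=t_n^{1/2}$. By \eqref{bog},
\[
|\cE(u_n)-4\pi|\lesssim t_n/|\log t_n|,\qquad M(t_n)\lesssim t_n^2/|\log t_n| .
\]
So there is a constant $K\ge4$ such that $(H_T)$ holds at $t_n$ for every $T\in[Kt_n,T_0]$. We apply \eqref{b2}, for as long as $u_n$ exists. With $T=Kt_n$ and $n$ large, it gives $\re(\zeta_n/b)\ge t_n/(2|\log t_n|)$ on $[t_n,Kt_n]$. For any $T\in[Kt_n,T_0]$, it gives $\re(\zeta_n/b)\ge T/8L$ on $[T/2,T]$. Hence $T_+(u_n)>T_0$ by Proposition \ref{crit}.

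\medskip
\textit{Step 2.} Let $(u_n)$ be any admissible sequence, and fix $T\le T_0$. For large $n$, $(H_T)$ holds at $t_n$. Also $\zeta_n(t_n)\to0$, by \eqref{n2}. So for large $n$, Proposition \ref{law} gives
\begin{equation}\label{as}
\Big|\frac{\zeta_n(t)}{\zeta_*(t)}-1\Big|\lesssim\frac1{|\log t|^{1/2}},\qquad
\nor{\Psi_n(t)}2^2\lesssim\frac t{|\log t|},\qquad M_n(t)\lesssim\frac{t^2}{|\log t|}
\end{equation}
for those $t\in[T/2,T]$ at which $u_n$ exists. Any interval $[\tau,T_0]$ is covered by finitely many such intervals. Taking $\tau<\liminf T_+(u_n)$ and using Proposition \ref{crit}, we see that $T_+(u_n)>T_0$ for large $n$. Thus, for each $\tau>0$, \eqref{as} holds on $[\tau,T_0]$ for large $n$. By \eqref{wt2}, we also have
\begin{equation}\label{as2}
\limsup_n\nor{\jx(u_n(\tau)-k)}2^2\lesssim\tau .
\end{equation}

\textit{Step 3.} Let $(u_n)$ and $(\tilde u_n)$ be admissible. By \eqref{as}, Proposition \ref{dif} applies to $u_n,\tilde u_n$ for fixed $\tau,T$ and large $n$. We claim that, for fixed $T$,
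\begin{equation}\label{io}
\lim_{\tau\to0}\limsup_{n\to\infty}\iota_n=0 .
\end{equation}
Indeed, in this double limit $\Psi_n(\tau)$ and $\jx(u_n(\tau)-k)$ tend to zero in $L^2$, by \eqref{as} and \eqref{as2}. By \eqref{n1} and \eqref{beta}, $(v_n,e_n)(\tau)\to(k,k_1)$ uniformly on each set $\{r\ge r_0\}$, $r_0>0$. Hence $Z_n(\tau)\to0$ and $\psi_n(\tau)\to ib\eta_T$ in $L^2$. The same holds for $\tilde u_n$, and \eqref{io} follows.

Now put
\[
\rho_*=\sup_{0<T\le T_0}\ \limsup_{n\to\infty}\ \sup_{[T/2,T]}\rho_n\le2 .
\]
By the finite covering, $\limsup_n\bar\rho_n\le\rho_*$ for all $\tau$ and $T$. Then \eqref{d2} and \eqref{io} give $\rho_*\le C|\log T_0|^{-1/2}\rho_*$. So $\rho_*=0$ if $T_0$ is small. By \eqref{d1} and \eqref{io}, $u_n-\tilde u_n\to0$ in $X\cap L^\infty$, locally uniformly on $(0,T_0]$.

Subsequences of admissible sequences are admissible. Therefore every admissible sequence is Cauchy, and all have the same limit $u_*$. This limit is a strong solution, and it has energy $4\pi$ by Step 1. The estimates in (i) follow from \eqref{as}, from \eqref{n1}, and from the bound $\nor{Q_\zeta-Q_{\zeta_*}}{\dot H^1\cap L^\infty}\lesssim|\zeta/\zeta_*-1|$. We define $u_*$ for $t<0$ by \eqref{rev}.

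\medskip
\textit{Step 4.} Let $u$ be as in (ii), on $(0,T)$. By \eqref{bog}, its Dirichlet energy is bounded near $t=0$. Inequality \eqref{wt2} passes to strong solutions. Letting first $t_0\to0$ and then $N\to\infty$, we get $\nor{\jx(u(t)-k)}2^2\lesssim t$ for small $t$. Fix $T'<T$ and $t_n\downarrow0$. Choose smooth solutions $u_n$ with $\nor{u_n-u}X\le1/n$ on $[t_n,T']$. This sequence is admissible, so $u=u_*$ on $(0,T']$. This proves (ii).

For (iii), note that two weak solutions which agree at a common endpoint can be joined, by continuity in $L^2$. For any $x_0\in\R^2$, the map $u_*(t,\cdot-x_0)$ is a weak solution on $[0,T_0]$ with datum $k$. It may be preceded by $u_*$ on $[-T_0,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
All constants in this proof are absolute. Let $\cE(u)\le4\pi$ and $\del=\nor\Psi2$. By \eqref{bog},
\begin{equation}\label{th}
4\pi-\cE(u)+\tfrac12\del^2+C_*b^2M\le C|b|\nor m2(1+\del).
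\end{equation}
Since $\nor m2^2\le2M$, Young's inequality gives $\del^2\le C/C_*$ for large $C_*$. So we may assume $\del\le\del_0$. Now insert \eqref{n2} in \eqref{th} and absorb the term $|b|\del M^{1/2}$. We obtain
\[
4\pi-\cE(u)+b^2M(t)\le C|b|\,\lam(t).
\]
If $\cE(u)<4\pi$, then $\lam$ is bounded below, and Proposition \ref{crit} gives (a). If $\cE(u)=4\pi$ and $T_+<\infty$, then $\lam(t)\to0$, and hence $M(t)\to0$. Theorem \ref{T2} (ii) gives (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{dif}]
All space-time norms are taken over $[\tau,T]$. The objects $S$, $w_\lam$ and $\cH$ refer to the radius of $u$. Since $\lam$ and $\tilde\lam$ are comparable, both $\psi$ and $\tilde\psi$ satisfy the first bound in \eqref{S}. Put
\[
\kappa=\nor{v-\tilde v}{L^\infty_{t,x}}+\nor{e-\tilde e}{L^\infty_{t,x}}+\nor{\jx(u-\tilde u)}{L^\infty_tL^2_x}+T^{-1/2}\nor{\psi-\tilde\psi}S .
\]
Then $\bar\rho\le\kappa\lesssim1$, and we may assume $\kappa>0$. We use the notation of Lemma \ref{apr} with the majorant
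\[
\omega=|\psi|+|\tilde\psi|+|b|\eta+|\psi-\tilde\psi|/\kappa .
\]
It satisfies $\mu\lesssim T^{1/2}$. Since $\Psi=\psi e-b\eta P$, we have $|\Psi|,|\tilde\Psi|\le\omega$ and $|\Psi-\tilde\Psi|\lesssim\kappa\omega$.

\medskip
\textit{Step 1.} We compare the maps and the frames. By \eqref{n1}, $|f|,|\tilde f|\le2$ for $r\ge\lam$, and $|g|,|\tilde g|\le2$ for $r\le\lam$. Let $\gamma=(f-\tilde f)(\lam)$, so that $|\gamma|\approx\rho$. Subtracting the equations \eqref{ode} gives
\begin{equation}\label{ff}
|f-\tilde f-\gamma\lam/r|\lesssim\kappa\,r\cH\omega\qquad(r\ge\lam).
\end{equation}
Together with the analogous bound for $g-\tilde g$, this yields
\begin{equation}\label{vv}
|v-\tilde v|/r\lesssim\rho\,w_\lam+\kappa\,\cH\omega .
\end{equation}
Consequently
\begin{equation}\label{gr}
|\nabla u|+|\nabla\tilde u|\lesssim\Gamma,\qquad |\nabla(u-\tilde u)|\lesssim\kappa\Gamma,\qquad
\nor{v-\tilde v}\infty\lesssim\bar\rho+T^{1/2}\kappa .
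\end{equation}
By \eqref{wt1},
\begin{equation}\label{xx}
\nor{\jx(u-\tilde u)}2\lesssim\iota+T^{1/2}\kappa .
\end{equation}
Next we subtract the equations \eqref{beta} and integrate from infinity to $\lam$. There we change charts, at the cost $O(\rho)$, and continue inwards. The difference of the terms $\alpha(\Psi)$ is $O(\kappa r\Gamma\omega)$. So
\begin{equation}\label{ee}
\nor{e-\tilde e}\infty\lesssim\nor{v-\tilde v}\infty+\int_0^\infty|v-\tilde v|\,dr+\kappa\nor{\Gamma\omega}1\lesssim\bar\rho+\iota+T^{1/2}\kappa,
\end{equation}
where we used \eqref{gr} and \eqref{xx}.

\medskip
\textit{Step 2.} We compare the helical fields. In \eqref{psi}, the parameter $\lam$ cancels between $H_\lam$ and $U$. So we may write both equations with the radius of $u$, and subtract. By \eqref{v3} and \eqref{vv},
\[
|m-\tilde m|/r^2\lesssim\kappa\,w_\lam^2+\kappa\,\Gamma\hat\omega .
\]
The first term on the right, multiplied by $\tilde\psi$, has the form $V_\lam^{1/2}F_3$ with
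\[
\nor{F_3}{L^2_{t,x}}\lesssim\kappa\nor{\tilde\psi}S\lesssim\kappa(T/L)^{1/2}.
\]

All other terms are built from brackets. When $u$ is replaced by $\tilde u$, a coefficient $h(v,e)$ changes by $O(\kappa)$, a factor $\nabla u$ by $O(\kappa\Gamma)$, and a factor $\Psi$ by $O(\kappa\omega)$. A factor $z$ changes by $O(\kappa)$ in $L^2(\jx^2dx)$. So the difference of two brackets obeys the bound used for that bracket in Lemma \ref{apr} or in \eqref{cut}, multiplied by $\kappa$. Explicitly, the remaining part of $U-\tilde U$ is $O(\kappa T^{1/2})$ in $L^2_{t,x}$, and
\begin{gather*}
\nor{A_1-\tilde A_1}2\lesssim\kappa,\qquad \nor{\eta_s(p-\tilde p)}{H^1(ds)}\lesssim\kappa L^{-1/2},\\
|\cN-\tilde\cN|\lesssim\kappa\,(\Gamma+1_\Omega w_\lam^2+\Gamma\hat\omega).
\end{gather*}
The term $(U-A_1)(\psi-\tilde\psi)$ is $O(\kappa T)$ in $L^{4/3}_{t,x}$. Proposition \ref{lin} and \eqref{tail} now give
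\begin{equation}\label{pp}
\nor{\psi-\tilde\psi}S\lesssim T^{1/2}\big(\iota+L^{-1/2}\kappa\big).
\end{equation}
Adding \eqref{gr}--\eqref{pp}, we find $\kappa\lesssim\bar\rho+\iota+L^{-1/2}\kappa$. For small $T_0$ this gives
\begin{equation}\label{ka}
\kappa\lesssim\bar\rho+\iota .
\end{equation}
Together with \eqref{gr}, this proves \eqref{d1}.

\medskip
\textit{Step 3.} We subtract the identities \eqref{Zt}. The constant $b$ cancels. After integration in time, the first two integrals contribute at most
\[
CT^{1/2}\big(\nor{\psi-\tilde\psi}S+\kappa\nor{\tilde\psi}S\big).
\]
By \eqref{vv} and \eqref{tail}, $|v-\tilde v|\lesssim\kappa T^{1/4}$ on $\Omega$. So the other three integrals contribute $O(\kappa T^{5/4})$. Using \eqref{S} and \eqref{pp}, we get
\begin{equation}\label{ZZ}
|Z-\tilde Z|\lesssim T\big(\iota+L^{-1/2}\kappa\big)\qquad\text{on }[\tau,T].
\end{equation}

Now let $t\in[T/2,T]$, so that $\lam\approx T/L$. For $r\ge\lam$ we have $|f|^2+|\tilde f|^2\lesssim\lam^2/r^2+T$. Hence
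\[
G(v)-G(\tilde v)=2(f-\tilde f)+O\big((\lam^2/r^2+T)\,|f-\tilde f|\big).
\]
By \eqref{S} and \eqref{pp}, the right side of \eqref{ff} is at most
\[
C\kappa\nor\omega2\lesssim T^{1/2}\big(\iota+L^{-1/2}\kappa\big).
\]
The region $r\le\lam$ contributes $O(\lam\kappa)$ to $Z-\tilde Z$. Integrating in $r$, we obtain
\[
Z-\tilde Z=2\gamma\lam\log(T^{1/2}/\lam)+O\big(T(\iota+L^{-1/2}\kappa)\big).
\]
Here $\lam\log(T^{1/2}/\lam)\approx T$. Comparison with \eqref{ZZ} gives $\rho(t)\lesssim\iota+L^{-1/2}\kappa$, and \eqref{d2} follows from \eqref{ka}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BRS} Barton-Singer, B., Ross, C., Schroers, B.J.: Magnetic skyrmions at critical coupling. Comm. Math. Phys. \textbf{375}, 2259--2280 (2020)
\bibitem{BPT} Bejenaru, I., Pillai, M., Tataru, D.: Near soliton evolution for $2$-equivariant Schr\"odinger maps in two space dimensions. arXiv:2408.16973
\bibitem{BT} Bejenaru, I., Tataru, D.: Near soliton evolution for equivariant Schr\"odinger maps in two spatial dimensions. Mem. Amer. Math. Soc. \textbf{228} (2014)
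\bibitem{BW} van den Berg, J.B., Williams, J.F.: (In-)stability of singular equivariant solutions to the Landau--Lifshitz--Gilbert equation. European J. Appl. Math. \textbf{24}, 921--948 (2013)
\bibitem{BDH} Bertsch, M., Dal Passo, R., van der Hout, R.: Nonuniqueness for the heat flow of harmonic maps on the disk. Arch. Ration. Mech. Anal. \textbf{161}, 93--112 (2002)
\bibitem{BPST} Burq, N., Planchon, F., Stalker, J.G., Tahvildar-Zadeh, A.S.: Strichartz estimates for the wave and Schr\"odinger equations with the inverse-square potential. J. Funct. Anal. \textbf{203}, 519--549 (2003)
\bibitem{CSU} Chang, N.-H., Shatah, J., Uhlenbeck, K.: Schr\"odinger maps. Comm. Pure Appl. Math. \textbf{53}, 590--602 (2000)
\bibitem{CQ} Chen, B., Qiu, Z.: Global existence of weak solutions for Landau--Lifshitz equation with helical derivatives. arXiv:2604.05340
\bibitem{CK} Christ, M., Kiselev, A.: Maximal functions associated to filtrations. J. Funct. Anal. \textbf{179}, 409--425 (2001)
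\bibitem{DCG} Derras-Chouk, A., Chudnovsky, E.M., Garanin, D.A.: Quantum collapse of a magnetic skyrmion. Phys. Rev. B \textbf{98}, 024423 (2018)
\bibitem{DW} Ding, W., Wang, Y.: Local Schr\"odinger flow into K\"ahler manifolds. Sci. China Ser. A \textbf{44}, 1446--1464 (2001)
\bibitem{DM} D\"oring, L., Melcher, C.: Compactness results for static and dynamic chiral skyrmions near the conformal limit. Calc. Var. Partial Differential Equations \textbf{56}, 60 (2017)
\bibitem{GKT} Gustafson, S., Kang, K., Tsai, T.-P.: Schr\"odinger flow near harmonic maps. Comm. Pure Appl. Math. \textbf{60}, 463--499 (2007)
\bibitem{GW} Gustafson, S., Wang, L.: Co-rotational chiral magnetic skyrmions near harmonic maps. arXiv:2004.00670
\bibitem{IMS} Ibrahim, S., Melcher, C., Shimizu, I.: Asymptotic stability of Bloch wall for dispersive Landau--Lifshitz equation. arXiv:2610.22978
\bibitem{JXYZ} Jendrej, J., Xu, J., Yuan, X., Zhao, L.: Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow. arXiv:2610.20313
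\bibitem{LMR} Le Coz, S., Martel, Y., Rapha\"el, P.: Minimal mass blow up solutions for a double power nonlinear Schr\"odinger equation. Rev. Mat. Iberoam. \textbf{32}, 795--833 (2016)
\bibitem{LM} Li, X., Melcher, C.: Stability of axisymmetric chiral skyrmions. J. Funct. Anal. \textbf{275}, 2817--2844 (2018)
\bibitem{Mel} Melcher, C.: Chiral skyrmions in the plane. Proc. R. Soc. A \textbf{470}, 20140394 (2014)
\bibitem{Me} Merle, F.: Determination of blow-up solutions with minimal mass for nonlinear Schr\"odinger equations with critical power. Duke Math. J. \textbf{69}, 427--454 (1993)
\bibitem{MRR} Merle, F., Rapha\"el, P., Rodnianski, I.: Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem. Invent. Math. \textbf{193}, 249--365 (2013)
\bibitem{P} Perelman, G.: Blow up dynamics for equivariant critical Schr\"odinger maps. Comm. Math. Phys. \textbf{330}, 69--105 (2014)
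\bibitem{Sh} Shimizu, I.: Local well-posedness for the Landau--Lifshitz equation with helicity term. J. Math. Phys. \textbf{63} (2022)
\bibitem{So} Soffer, A.: Monotonic local decay estimates. arXiv:1110.6549
\bibitem{Ta} Tao, T.: Spherically averaged endpoint Strichartz estimates for the two-dimensional Schr\"odinger equation. Comm. Partial Differential Equations \textbf{25}, 1471--1485 (2000)
\bibitem{To} Topping, P.: Reverse bubbling and nonuniqueness in the harmonic map flow. Int. Math. Res. Not. \textbf{2002}, 505--520 (2002)
\bibitem{WZZ} Wei, J., Zhang, Q., Zhou, Y.: Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two. Preprint (2022, revised 2025)
\bibitem{XZ} Xu, J., Zhao, L.: Blowup dynamics for smooth equivariant solutions to energy critical Landau--Lifschitz flow. arXiv:2012.13879
\end{thebibliography}

\end{document}
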